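\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem{openproblem}[conjecture]{Open Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Sp}{\mathit{Sp}}
\newcommand{\TotSp}{\mathit{TotSp}}
\newcommand{\VarSp}{\mathit{VarSp}}
\newcommand{\MSp}{\mathit{MSp}}
\newcommand{\PSPACE}{\textsf{PSPACE}}
\newcommand{\EXPTIME}{\textsf{EXPTIME}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}

\title{On Coordinate Pointers and\\ the PSPACE-Completeness of Resolution Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The clause space of an unsatisfiable CNF formula is the number of clauses that
must be kept in memory to refute it in resolution. The complexity of determining
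this number has remained open, although the corresponding problems for tree-like
space, depth and width have been classified.

We prove that the problem is \PSPACE-complete, already for $3$-CNF formulas. For
$k$-CNF formulas over $N$ variables, it is \PSPACE-hard even to approximate
clause space within a factor $N^{1-1/k-\eps}$, while a factor $N+2$ is trivial.
The same reduction applies to total space, variable space, and space in DNF
resolution and polynomial calculus. It also shows that approximating resolution
width, or the logarithm of resolution length, within a polynomial factor is
\EXPTIME-hard. Our formulas use the coordinate vectors of [Nordstr\"om and
Razborov 2009] as pointers in a two-player version of the construction of
[Atserias and M\"uller 2020].
\end{abstract}

\section{Introduction}

The \emph{clause space} $\Sp(F)$ of an unsatisfiable CNF formula $F$ is the least
$s$ such that $F$ has a resolution refutation that never holds more than $s$
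clauses in memory. The measure goes back to Esteban and Tor\'an~\cite{ET01} and
Alekhnovich et al.~\cite{ABRW02}. It is at most $N+2$ for formulas over $N$
variables, and these papers show that linear space is sometimes necessary.

Since a memory configuration has polynomial size, one can decide in polynomial
space whether $\Sp(F)\le s$. The obvious source of a matching hardness result is
pebbling, which is \PSPACE-complete in both its black and its black-white
version~\cite{GLT80,HP10}. This route runs into difficulties. The plain pebbling
formula of any graph has constant clause space~\cite{Ben09}. After substituting
parities for its variables, the clause space lies between the black-white
pebbling price and a constant multiple of the black pebbling price~\cite{BN11}.
But the known \PSPACE-hardness results for pebbling tolerate only an additive
error~\cite{CLNV15}, so they do not survive the loss of a constant factor. The
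following problem has thus remained open (see, e.g., the survey~\cite{Nor13}).
\begin{quotation}
\noindent
\emph{Given a CNF formula $F$ and an integer $s$, is it \PSPACE-complete to
decide whether $F$ has a resolution refutation in clause space at most $s$?}
\end{quotation}

Several neighbouring questions have been answered. Hertel and
Urquhart~\cite{HU07} proved \PSPACE-completeness for the clause space of
\emph{tree-like} refutations, and Chan~\cite{Cha13} did so for resolution depth.
Hertel and Pitassi announced it for total space, which counts literals, in the
conference version of~\cite{HP10}. Berkholz~\cite{Ber12} showed that resolution
width is \EXPTIME-complete. These results concern exact values. Large gaps are
known at the level of \textsf{NP}-hardness, through the proof by Atserias and
M\"uller~\cite{AM20} that resolution is hard to automate and its extension
in~\cite{dRGNPRS21}.

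We answer the question affirmatively, with a gap close to the largest possible.
For all $k\ge3$ and $\eps>0$, it is \PSPACE-hard to distinguish unsatisfiable
$k$-CNF formulas of clause space at most $N^{\eps}$ from those of clause space at
least $N^{1-1/k-\eps}$. In fact the easy formulas have small depth and the hard
ones need large width, so the result covers every space measure that lies between
these two.

The proof builds on two earlier ideas. Nordstr\"om and Razborov~\cite{NR09}
constructed minimally unsatisfiable sets of $\mathrm{O}(m)$ $k$-DNF formulas over
about $m^k$ variables. They let $k-1$ coordinate vectors of weight one select one
of $m^{k-1}$ parallel instances, so that a term spends $k-1$ literals on an
address and one literal on the instance found there. We turn this device into a
pointer in $k$-CNF. It lets each of $m^{k-1}$ records refer to any other, while a
single record stays much smaller than the number of records. This is what gives
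us bounded clause width together with an almost linear gap.

The second idea is from~\cite{AM20} (see also~\cite{Pud03,dRGNPRS21}). There, a
formula claims that a short resolution refutation is written in a table of
records. The claim is hard to refute whenever some exponentially long refutation
exists, since an adversary can pretend that it fits in the table. We let the
table hold a winning strategy in a game instead. A refutation then chooses the
moves of one player by deciding which pointers to follow, and the table supplies
the moves of the other. This alternation lifts the hardness from \textsf{NP} to
\PSPACE{} and \EXPTIME.

Section~\ref{sec:prelim} collects definitions and known facts. The reduction is
in Section~\ref{sec:gap}, its consequences for the individual measures are in
Section~\ref{sec:implications}, and Section~\ref{sec:conclusion} lists two
remaining questions.

\section{Preliminaries}
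\label{sec:prelim}

A \emph{$k$-CNF formula} is a set of clauses with at most $k$ literals each.
Throughout, $k$ is a constant, on which asymptotic notation may depend. We write
$[y=\beta]$ for the literal $y$ if $\beta=1$ and for $\ol y$ if $\beta=0$, and
$[y\ne\beta]$ for its negation.

A \emph{resolution refutation} of $F$ is a sequence of sets of clauses, called
\emph{configurations}. The first is empty and the last contains the empty clause.
Each step downloads a clause of $F$, erases a clause, or infers $C\lor C'$ from
clauses $C\lor y$ and $C'\lor\ol y$ in the configuration. The \emph{length} is
the number of downloads and inferences, the \emph{width} is the size of a largest
clause, and the \emph{depth} is the length of a longest chain of inferences
leading to the empty clause. The \emph{clause space}, \emph{total space} and
\emph{variable space} are the largest numbers of clauses, literal occurrences and
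distinct variables in a configuration. Minimizing each measure over all
refutations of $F$ gives $L(F)$, $W(F)$, $D(F)$, $\Sp(F)$, $\TotSp(F)$ and
$\VarSp(F)$, respectively. Clearly $W(F)\le\VarSp(F)\le\TotSp(F)$.

In \emph{$t$-DNF resolution}~\cite{Kra01}, the lines are $t$-DNF formulas over
the variables of $F$. One may add terms to a line, remove literals from a term,
or apply one of the rules
\[
\frac{G\lor T\qquad G'\lor T'}{G\lor G'\lor(T\land T')}
\qquad\qquad
\frac{G\lor(l_1\land\dots\land l_i)\qquad G'\lor\ol l_1\lor\dots\lor\ol l_i}{G\lor G'}
\]
as long as all terms have size at most $t$. These rules are \emph{strongly
sound}: a partial assignment that satisfies a term of every premise also
satisfies a term of the conclusion. Let $\Sp_t(F)$ be defined like $\Sp(F)$,
counting lines. Every resolution refutation is a $t$-DNF resolution refutation,
so $\Sp_t(F)\le\Sp(F)$. Finally, $\MSp(F)$ denotes monomial space in polynomial
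calculus resolution~\cite{ABRW02} over any fixed field. All we need about it is
in Theorem~\ref{th:known}.

Our upper bounds rest on two standard lemmas.

\begin{lemma}[folklore]
\label{lem:tree}
Let $\alpha$ be an assignment to $v$ variables and let $\mathcal C$ be a set of
clauses. Suppose there is a decision tree of depth at most $\delta$, querying
other variables, such that at every leaf $\alpha$ and the answers together
falsify a clause of $\mathcal C$. Then some clause falsified by $\alpha$ can be
derived from $\mathcal C$ in depth at most $\delta$ and width at most $v+\delta$.
\end{lemma}

\begin{proof}
Working upwards from the leaves, label each node with a clause falsified by
$\alpha$ and the answers leading to that node. If the label of some child does
not mention the queried variable, reuse it. Otherwise resolve the two labels.
\end{proof}

In particular, $D(F)\le N$ for every unsatisfiable $F$ over $N$ variables.

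\begin{lemma}[\cite{ET01}]
\label{lem:depth}
$\Sp(F)\le D(F)+2$ and $\TotSp(F)\le D(F)\,(D(F)+2)$.
\end{lemma}

\begin{proof}
Unfold a refutation of depth $D(F)$ into a tree and evaluate it recursively,
storing one premise while deriving the other. This uses at most $D(F)+2$ clauses.
Each has at most $D(F)$ literals, since every inference on its way to the empty
clause removes at most one of them.
\end{proof}

\begin{theorem}
\label{th:known}
Let $F$ be an unsatisfiable $k$-CNF formula over $N$ variables. Then
\begin{enumerate}
\item $L(F)=\exp\bigl(\Omega((W(F)-k)^2/N)\bigr)$ if $W(F)\ge k$ \textup{\cite{BW01}};
\item $\TotSp(F)=\Omega(W(F)^2)$ \textup{\cite{Bon16}};
\item $\MSp(F)=\mathrm{O}(\Sp(F))$ \textup{\cite{ABRW02}} and
      $W(F)\le\mathrm{O}(\MSp(F)^2)+k$ \textup{\cite{GKT19}}.
\end{enumerate}
\end{theorem}

Theorem~\ref{th:known} is not needed for the results on clause space. We next
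describe the games from which we reduce.

\begin{definition}
A \emph{game} $\Gamma$ consists of a start position $p^*\in\{0,1\}^n$ and a
$3$-CNF formula $R(p,q^0,q^1,z)$, where $p,q^0,q^1$ are vectors of $n\ge1$
variables and $z$ is a vector of auxiliary variables. A pair of positions
$(q^0,q^1)$ is an \emph{offer at} the position $p$ if $R(p,q^0,q^1,z)$ holds for
some~$z$. A position has \emph{rank at most $0$} if there is no offer at it, and
\emph{rank at most $r+1$} if every offer at it contains a position of rank at
most~$r$. A position without finite rank is \emph{safe}.
\end{definition}

One should think of a Defender who makes an offer and a Challenger who picks one
of its two members as the next position. The Defender loses when there is no
offer to make. As there are only finitely many offers, every safe position has an
offer consisting of two safe positions.

\begin{lemma}[after \cite{CKS81}]
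\label{lem:games}
For every $Q\in\EXPTIME$ there is a polynomial-time map from strings $w$ to games
such that the start position has finite rank if $w\in Q$ and is safe otherwise.
If $Q\in\PSPACE$, the rank in the first case can be bounded by a polynomial
in~$|w|$.
\end{lemma}

\begin{proof}
By~\cite{CKS81}, $Q$ is decided by an alternating Turing machine in polynomial
space, and even in polynomial time if $Q\in\PSPACE$. We may assume that all
branches halt and that every non-halting configuration has two successors.
Positions encode configurations, and $p^*$ encodes the initial one. At an
existential configuration the only offer is the pair of successors. At a
universal one the offers are the pairs $(q,q)$ with $q$ a successor. At a
rejecting halting configuration $p$ the only offer is $(p,p)$. No other position
has an offer. This relation is computed by a circuit of polynomial size, and we
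obtain $R$ by introducing a variable for each gate.

Consider the configurations reachable from $p^*$. By induction on $r$, one that
leads to acceptance and has a computation tree of height at most $r$ has rank at
most $r$. One that does not lead to acceptance has an offer consisting of
configurations that do not either, so all of these are safe.
\end{proof}

\section{A Gap Theorem for Resolution Space}
\label{sec:gap}

This section is devoted to the following reduction.

\begin{theorem}
\label{th:gap}
Fix $k\ge3$, $\eps>0$ and $Q\in\EXPTIME$. There is a polynomial-time map from
strings $w$ to unsatisfiable $k$-CNF formulas $F$ over $N\ge|w|$ variables with
these properties.
\begin{enumerate}
\item If $w\in Q$, then $W(F)\le N^{\eps}$. If in addition $Q\in\PSPACE$, then
      $D(F)\le N^{\eps}$.
\item If $w\notin Q$, then $W(F)\ge N^{1-1/k-\eps}$, and
      $\Sp_t(F)\ge N^{1-1/k-\eps}/t$ for every $t\ge1$.
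\end{enumerate}
\end{theorem}

The formula describes a table with $m^{k-1}$ records. Each record holds a
position, an offer at that position, and two pointers to records holding the
offered positions. If the Challenger can win, a refutation follows a winning
strategy through the table until it meets a defective record. If the Defender can
win, the only thing wrong with the table is that it is too small, and noticing
this requires looking at a constant fraction of it at once. We begin with the
pointers.

\subsection{A Pointer Formula with $k-1$ Coordinates}
\label{sec:pointer}

Let $m=2^h$ with $h\ge1$, and let $I=\{0,1\}^h$. An \emph{address} is a tuple
$b=(i_1,\dots,i_{k-1})\in I^{k-1}$, so there are $M=m^{k-1}$ addresses. Suppose
that we have a \emph{source} vector $q=(q_1,\dots,q_n)$ of variables, and a
\emph{target} vector $p^b=(p^b_1,\dots,p^b_n)$ for each address $b$. We want to
express that some target equals the source.

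For $1\le j<k$ we introduce a variable $x^j_\sigma$ for each binary string
$\sigma$ of length at most $h$, including the empty string $\Lambda$. The
variables $x^j_i$ with $i\in I$ form the $j$th \emph{coordinate vector}, and the
others serve to give it positive weight. We also introduce variables
$u_{i,\nu,\beta}$ for $i\in I$, $1\le\nu\le n$ and $\beta\in\{0,1\}$, which
combine the first coordinate with one bit of the source. The \emph{pointer
formula} consists of the clauses
\begin{subequations}
\begin{align}
& x^j_\Lambda && 1\le j<k, \label{eq:root}\\
& \ol x^j_\sigma\lor x^j_{\sigma0}\lor x^j_{\sigma1}
   && 1\le j<k,\ |\sigma|<h, \label{eq:branch}\\
& \ol x^1_i\lor[q_\nu\ne\beta]\lor u_{i,\nu,\beta}
   && \text{all } i,\nu,\beta, \label{eq:merge}\\
& \ol u_{i_1,\nu,\beta}\lor\ol x^2_{i_2}\lor\dots\lor\ol x^{k-1}_{i_{k-1}}
   \lor[p^b_\nu=\beta]
   && \text{all } b=(i_1,\dots,i_{k-1}),\nu,\beta. \label{eq:copy}
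\end{align}
\end{subequations}
This is a $k$-CNF formula. We call its $(k-1)(2m-1)+2mn$ variables $x$ and $u$
\emph{private}, and note that every clause contains a private variable. We need
two properties.

\medskip\noindent
\textbf{A pointer can be followed with few queries.}
For each $j$, query $x^j_\Lambda$. Then repeatedly query both children of the
current true variable and move to a true child. After at most $(k-1)(2h+1)$
queries in all, we have either falsified a clause \eqref{eq:root} or
\eqref{eq:branch}, or found an address $b=(i_1,\dots,i_{k-1})$ with
$x^1_{i_1}=\dots=x^{k-1}_{i_{k-1}}=1$.

In the latter case, suppose we also know $q$ and $p^b$, and that
$\beta=q_\nu\ne p^b_\nu$ for some $\nu$. One more query, to $u_{i_1,\nu,\beta}$,
then falsifies \eqref{eq:merge} if the answer is $0$ and \eqref{eq:copy} if it
is~$1$. In particular, every satisfying assignment has $p^b=q$ for some~$b$.

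\medskip\noindent
\textbf{A pointer can be aimed at any target without constraining the others.}
Fix a value of $q$ and an address $b=(i_1,\dots,i_{k-1})$. We say that the
pointer is \emph{aimed at} $b$ if its private variables are set as follows:
$x^j_\sigma=1$ exactly when $\sigma$ is a prefix of $i_j$, and
$u_{i,\nu,\beta}=1$ exactly when $i=i_1$ and $\beta=q_\nu$. Every coordinate
vector then has weight one, and \eqref{eq:root}--\eqref{eq:merge} are satisfied.
A clause \eqref{eq:copy} with an address other than $b$, or with
$\beta\ne q_\nu$, is satisfied by one of its first $k-1$ literals. The remaining
$n$ clauses reduce to the literals $[p^b_\nu=q_\nu]$.

\subsection{The Strategy Formula}
\label{sec:formula}

Let $\Gamma=(p^*,R)$ be a game in which $R$ has $v$ variables, counting all of
$p,q^0,q^1,z$. For every address $a$, take a fresh copy
$p^a,q^{a,0},q^{a,1},z^a$ of these variables and call them the \emph{main
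variables} of $a$. Fix an address $o$. The $k$-CNF formula $F_m(\Gamma)$ consists
of
\begin{subequations}
\begin{align}
& [p^o_\nu=p^*_\nu] && 1\le\nu\le n, \label{eq:start}\\
& R(p^a,q^{a,0},q^{a,1},z^a) && a\in I^{k-1}, \label{eq:offer}\\
& P^{a,e} && a\in I^{k-1},\ e\in\{0,1\}, \label{eq:pointers}
\end{align}
\end{subequations}
where $P^{a,e}$ is a pointer formula with source $q^{a,e}$, targets $p^b$ for
$b\in I^{k-1}$, and its own private variables. The \emph{record} $a$ consists of
the main variables of $a$ and the private variables of $P^{a,0}$ and $P^{a,1}$.
The records partition the variables of $F_m(\Gamma)$, whose number is
\begin{equation}
\label{eq:N}
N=M\bigl(v+2(k-1)(2m-1)+4mn\bigr).
\end{equation}

\begin{lemma}
\label{lem:upper}
Let $\delta=(k-1)(2h+1)+v+1$. If $p^*$ has rank at most $T$, then $F_m(\Gamma)$
has a refutation of depth at most $(T+1)\delta$ and width at most $v+\delta$.
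\end{lemma}

\begin{proof}
We prove the following claim by induction on $r$. Let $\alpha$ be an assignment
to the main variables of an address $a$ such that $\alpha(p^a)$ has rank at most
$r$. Then some clause falsified by $\alpha$ has a derivation of depth at most
$r\delta$ and width at most $v+\delta$.

If $\alpha$ falsifies a clause of \eqref{eq:offer}, we take that clause. This
always happens when $r=0$. Otherwise $(\alpha(q^{a,0}),\alpha(q^{a,1}))$ is an
offer at $\alpha(p^a)$, so $\alpha(q^{a,e})$ has rank at most $r-1$ for some $e$.
Build a decision tree that first follows the pointer $P^{a,e}$. If no clause is
falsified on the way, the tree obtains an address $b$ and queries the main
variables of $b$ (if $b=a$, it knows them already). Let $\alpha'$ be their
values. There are two cases.
\begin{enumerate}
\item If $\alpha'(p^b)\ne\alpha(q^{a,e})$, one more query falsifies a clause of
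      $P^{a,e}$.
\item If $\alpha'(p^b)=\alpha(q^{a,e})$, the induction hypothesis gives a clause
      falsified by $\alpha'$ that is derivable in depth $(r-1)\delta$ and width
      $v+\delta$.
\end{enumerate}
The tree has depth at most $\delta$, so the claim follows from
Lemma~\ref{lem:tree}.

Finally, consider the tree that queries the $v$ main variables of $o$. Each leaf
falsifies either a clause \eqref{eq:start} or a clause provided by the claim with
$r=T$. Applying Lemma~\ref{lem:tree} with the empty assignment yields the empty
clause in depth at most $v+T\delta$.
\end{proof}

For the lower bound we use an adversary who fills in whole records at a time, as
in~\cite{AM20}. The way such an adversary yields width and space bounds is
standard~\cite{AD08,EGM04}, but we include the argument.

\begin{lemma}
\label{lem:lower}
Suppose that $p^*$ is safe. Then every resolution refutation of $F_m(\Gamma)$ has
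width at least $M/3-1$, and every $t$-DNF resolution refutation has a
configuration with at least $(M/3-k)/t$ lines.
\end{lemma}

\begin{proof}
Let $\rho$ assign exactly the variables of the records in a set $A$. We call
$\rho$ \emph{consistent} if there are a set of addresses $B\supseteq A\cup\{o\}$
and a map $\lambda$ from $B$ to safe positions, with $\lambda(o)=p^*$, such that
for every $a\in A$:
\begin{itemize}
\item $\rho(p^a)=\lambda(a)$, and $\rho$ satisfies $R(p^a,q^{a,0},q^{a,1},z^a)$;
\item for $e=0,1$, the pointer $P^{a,e}$ is aimed at some $b\in B$ with
      $\lambda(b)=\rho(q^{a,e})$.
\end{itemize}
The empty assignment is consistent. Dropping records preserves consistency, with
the same $B$ and $\lambda$.

\medskip\noindent
\textbf{A consistent assignment falsifies no clause of $F_m(\Gamma)$.}
A clause of \eqref{eq:start} or \eqref{eq:offer} lies within one record. It is
satisfied if that record is in $A$, and unassigned otherwise. (It is not empty,
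since there is an offer at $p^*$.) If $a\notin A$, every clause of $P^{a,e}$ has
an unassigned private variable. If $a\in A$ and $P^{a,e}$ is aimed at $b$, then
all its clauses are satisfied, except possibly those that reduce to
$[p^b_\nu=\lambda(b)_\nu]$. These literals are true if $b\in A$ and unassigned
otherwise.

\medskip\noindent
\textbf{A consistent assignment extends consistently to any $A'\supseteq A$ with
$|A'|<M/3$.}
It suffices to add one record $a\notin A$, assuming that $3(|A|+1)\le M-1$.
Shrink $B$ so that it contains only $o$, the members of $A$, and the addresses at
which their pointers are aimed. If now $a\notin B$, add it and put
$\lambda(a)=p^*$. Then $|B|\le3|A|+2\le M-2$, so there are distinct addresses
$b_0,b_1\notin B$.

As $\lambda(a)$ is safe, there are safe positions $q^0,q^1$ and a string $z$ with
$R(\lambda(a),q^0,q^1,z)$. Give these values to the main variables of $a$. For
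$e=0,1$, aim $P^{a,e}$ at $b_e$, add $b_e$ to $B$, and put $\lambda(b_e)=q^e$.
The resulting assignment is consistent.

\medskip
Now suppose that a resolution refutation has width $w_0$ with $w_0+1<M/3$. We
walk backwards from the empty clause, keeping a consistent assignment to at most
$w_0$ records that falsifies the current clause. If this clause was inferred by
resolving over $y$, extend the assignment to the record of $y$. One premise is
then falsified. Move to it, and drop the records that it does not mention. The
walk ends at a falsified clause of $F_m(\Gamma)$, which is impossible.

Finally, suppose that a $t$-DNF resolution refutation holds at most $s$ lines at
a time, where $ts+k<M/3$. We go through it forwards, keeping a consistent
assignment to at most $ts$ records that satisfies a term of every line in the
current configuration. When a clause is downloaded, extend the assignment to the
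at most $k$ records that it mentions. The clause is then fully assigned and not
falsified, so it is satisfied. Erasures need no extension, and by strong
soundness neither do inferences. After each step, choose one satisfied term in
each line, and keep only the at most $ts$ records that these terms mention. The
last configuration contains a line with no terms, a contradiction.
\end{proof}

It remains to make the formula unsatisfiable in all cases and to choose $m$.

\begin{proof}[Proof of Theorem~\ref{th:gap}]
Let $\Gamma_0$ be the game that Lemma~\ref{lem:games} assigns to $w$. Let $S$ be
a polynomial in $|w|$ that bounds $|w|$ and the number of variables of
$\Gamma_0$. If $Q\in\PSPACE$, let $S$ also dominate the rank bound of that lemma.
We may assume that $S$ exceeds any given constant depending on $k$ and $\eps$.
Let $m=2^h$ be the least power of two with $m\ge S^{\lceil1/\eps\rceil}$, and put
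$\ell=(k-1)h+1$.

We modify the game so that it remembers the last $\ell$ choices of the
Challenger. The positions of $\Gamma$ are the pairs $(p,\eta)$ with $p$ a
position of $\Gamma_0$ and $\eta\in\{0,1\}^\ell$, and the start position is
$(p^*,0^\ell)$. The offers at $(p,\eta)$ are the pairs
\[
\bigl((q^0,\eta_2\cdots\eta_\ell0),\ (q^1,\eta_2\cdots\eta_\ell1)\bigr)
\]
for which $(q^0,q^1)$ is an offer at $p$. This adds $3\ell$ variables and some
clauses of size at most two, and it does not change ranks. Let $F=F_m(\Gamma)$.
This formula can be constructed in polynomial time.

Suppose that $F$ had a satisfying assignment. By the first property of pointers,
whenever $\eta$ occurs in the position of some record, so do
$\eta_2\cdots\eta_\ell0$ and $\eta_2\cdots\eta_\ell1$. Hence all $2^\ell=2M$
strings occur, although there are only $M$ records. So $F$ is unsatisfiable.

Since $h=\mathrm{O}(\log S)$ and $S$ is large, the game $\Gamma$ has
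$n\le v\le2S$, and $\delta\le3S$. By \eqref{eq:N},
\[
m^k\le N\le(4k+10)\,S\,m^k .
\]
In particular $N\ge|w|$ and $N^\eps\ge m^{3\eps}\ge S^3$.

If $w\in Q$, Lemma~\ref{lem:upper} gives $W(F)\le5S\le N^\eps$. If moreover
$Q\in\PSPACE$, it gives $D(F)\le3S(S+1)\le N^\eps$. If $w\notin Q$, then
Lemma~\ref{lem:lower} applies, and the stated bounds follow because
\[
N^{1-1/k-\eps}\le\frac{(4k+10)\,S\,M}{S^3}\le\frac M3-k .\qedhere
\]
\end{proof}

\section{Implications for Space, Width and Length}
\label{sec:implications}

An algorithm \emph{approximates} a measure $\mu$ \emph{within a factor} $\phi$
if, given an unsatisfiable formula $F$ over $N$ variables, it outputs a number
between $\mu(F)$ and $\phi(N)\mu(F)$. By Lemma~\ref{lem:depth}, clause space can
be approximated within $N+2$, and total space within $N(N+2)$, by simply
outputting these numbers. Our main result answers the question in the
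introduction, and shows that the exponents of these trivial approximations cannot
be improved for general CNF formulas unless $\textsf{P}=\PSPACE$.

\begin{theorem}
\label{th:space}
Let $\mu$ be $\Sp$, $\TotSp$, or $\Sp_t$ for a fixed $t$. Given $F$ and $s$, it
is \PSPACE-complete to decide whether $\mu(F)\le s$, even for unsatisfiable
$3$-CNF formulas. Moreover, for all $k\ge3$ and $\eps>0$, it is \PSPACE-hard on
unsatisfiable $k$-CNF formulas to approximate
\begin{enumerate}
\item $\Sp$, $\Sp_t$ and $\VarSp$ within a factor $N^{1-1/k-\eps}$;
\item $\TotSp$ within a factor $N^{2-2/k-\eps}$;
\item $\MSp$ within a factor $N^{(1-1/k)/2-\eps}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $\eps<1/4$. Apply Theorem~\ref{th:gap} to a \PSPACE-complete
language $Q$, with $\gamma=\eps/5$ in place of $\eps$.

If $w\in Q$, then $D(F)\le N^\gamma$. By Lemma~\ref{lem:depth} and
Theorem~\ref{th:known}, all five measures are then $\mathrm{O}(N^{2\gamma})$.

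If $w\notin Q$, put $K=N^{1-1/k-\gamma}$. Then $\Sp(F)\ge\Sp_1(F)\ge K$, and also
$\Sp_t(F)\ge K/t$ and $\VarSp(F)\ge W(F)\ge K$. Theorem~\ref{th:known} gives
$\TotSp(F)=\Omega(K^2)$ and $\MSp(F)=\Omega(\sqrt K)$.

For each measure, the ratio between the two cases is $\Omega(N^\gamma)$ times the
factor in the statement. It therefore exceeds that factor for all but finitely
many $w$, which can be handled separately. This proves hardness of approximation.
Taking $k=3$ and $s=\lfloor N^{1/5}\rfloor$ proves hardness of the exact
problems.

For membership, recall that $\mu(F)\le(N+2)^2$ whenever $F$ is unsatisfiable, so
we may assume that $s\le(N+2)^2$. Every configuration of measure at most $s$ then
has polynomial size. A nondeterministic machine can guess a refutation one step
at a time, storing only the current configuration, and Savitch's
theorem~\cite{Sav70} puts the problem in \PSPACE.
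\end{proof}

The width bound in Lemma~\ref{lem:upper} does not depend on how long the game
lasts. For width and length we can therefore use exponentially long games. This
turns the exact hardness result of~\cite{Ber12} into a polynomial gap.

\begin{theorem}
\label{th:width}
For all $k\ge3$ and $0<\eps<1/6$, it is \EXPTIME-hard to distinguish between the
following two cases for an unsatisfiable $k$-CNF formula $F$ over $N$ variables:
\begin{enumerate}
\item $W(F)\le N^\eps$ and $L(F)\le2^{N^\eps}$;
\item $W(F)\ge N^{1-1/k-\eps}$ and $L(F)\ge2^{N^{1-2/k-\eps}}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem~\ref{th:gap} to an \EXPTIME-complete language $Q$, with $\eps/3$ in
place of $\eps$. The width bounds are immediate. If $w\in Q$, a refutation of
width at most $N^{\eps/3}$ contains at most $(2N+1)^{N^{\eps/3}}$ distinct
clauses, and each needs to be derived only once. If $w\notin Q$,
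Theorem~\ref{th:known} gives
$L(F)=\exp\bigl(\Omega(N^{1-2/k-2\eps/3})\bigr)$. Both length bounds follow for
all sufficiently long $w$.
\end{proof}

Since $\textsf{P}\ne\EXPTIME$, no polynomial-time algorithm distinguishes these
two cases, without any complexity assumption. The statement about length is
incomparable with that of~\cite{AM20}, where the hardness is only for
\textsf{NP} but the easy formulas have refutations of polynomial length.

The use of several coordinates matters in this last proof. With a single
coordinate vector of dimension $M$ in every pointer, the formula would have at
least $M^2$ variables, and a width bound of order $M$ would give nothing through
Theorem~\ref{th:known}. Pointers written in binary, as in~\cite{dRGNPRS21}, avoid
this loss, but at the price of clauses of logarithmic width.

\section{Concluding Remarks and Open Problems}
\label{sec:conclusion}

Our reduction leaves two natural questions.

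The first concerns the size of the gap for a fixed $k$. The exponent $1-1/k$
tends to the optimal value $1$, but it is only $2/3$ for $3$-CNF formulas. The
loss arises because every record may point to every other. Restricting the
pointers to the edges of a sparse expander looks like the natural remedy. The
adversary would then have to prevent a record from running out of free
neighbours, and we have not carried this out.

\begin{conjecture}
For every $\eps>0$, it is \PSPACE-hard to approximate the clause space of
unsatisfiable $3$-CNF formulas with $C$ clauses within a factor $C^{1-\eps}$.
\end{conjecture}

The second concerns very small space. Our refutations read whole positions of the
game, so the threshold $s$ in Theorem~\ref{th:space} grows with the formula. For
a constant bound on width, a refutation can be found in polynomial time by
deriving all narrow clauses. A constant number of clauses, on the other hand, can
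still form exponentially many configurations.

\begin{openproblem}
Is there a constant $s$ for which it is \PSPACE-complete, or at least
\textsf{NP}-hard, to decide whether $\Sp(F)\le s$?
\end{openproblem}

\begin{thebibliography}{dRGNPRS21}

\bibitem[ABRW02]{ABRW02}
M.~Alekhnovich, E.~Ben-Sasson, A.~Razborov, and A.~Wigderson.
Space complexity in propositional calculus.
\emph{SIAM Journal on Computing}, 31(4), 2002.

\bibitem[AD08]{AD08}
A.~Atserias and V.~Dalmau.
A combinatorial characterization of resolution width.
\emph{Journal of Computer and System Sciences}, 74(3), 2008.

\bibitem[AM20]{AM20}
A.~Atserias and M.~M\"uller.
Automating resolution is NP-hard.
\emph{Journal of the ACM}, 67(5), 2020.

\bibitem[Ben09]{Ben09}
E.~Ben-Sasson.
Size-space tradeoffs for resolution.
\emph{SIAM Journal on Computing}, 38(6), 2009.

\bibitem[Ber12]{Ber12}
C.~Berkholz.
On the complexity of finding narrow proofs.
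In \emph{Proc.\ FOCS}, 2012.

\bibitem[BN11]{BN11}
E.~Ben-Sasson and J.~Nordstr\"om.
Understanding space in proof complexity: Separations and trade-offs via
substitutions.
In \emph{Proc.\ Innovations in Computer Science}, 2011.

\bibitem[Bon16]{Bon16}
I.~Bonacina.
Total space in resolution is at least width squared.
In \emph{Proc.\ ICALP}, 2016.

\bibitem[BW01]{BW01}
E.~Ben-Sasson and A.~Wigderson.
Short proofs are narrow---resolution made simple.
\emph{Journal of the ACM}, 48(2), 2001.

\bibitem[Cha13]{Cha13}
S.~M.~Chan.
Just a pebble game.
In \emph{Proc.\ CCC}, 2013.

\bibitem[CKS81]{CKS81}
A.~Chandra, D.~Kozen, and L.~Stockmeyer.
Alternation.
\emph{Journal of the ACM}, 28(1), 1981.

\bibitem[CLNV15]{CLNV15}
S.~M.~Chan, M.~Lauria, J.~Nordstr\"om, and M.~Vinyals.
Hardness of approximation in PSPACE and separation results for pebble games.
In \emph{Proc.\ FOCS}, 2015.

\bibitem[dRGNPRS21]{dRGNPRS21}
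S.~F.~de Rezende, M.~G\"o\"os, J.~Nordstr\"om, T.~Pitassi, R.~Robere, and
D.~Sokolov.
Automating algebraic proof systems is NP-hard.
In \emph{Proc.\ STOC}, 2021.

\bibitem[EGM04]{EGM04}
J.~L.~Esteban, N.~Galesi, and J.~Messner.
On the complexity of resolution with bounded conjunctions.
\emph{Theoretical Computer Science}, 321(2--3), 2004.

\bibitem[ET01]{ET01}
J.~L.~Esteban and J.~Tor\'an.
Space bounds for resolution.
\emph{Information and Computation}, 171(1), 2001.

\bibitem[GKT19]{GKT19}
N.~Galesi, L.~A.~Ko{\l}odziejczyk, and N.~Thapen.
Polynomial calculus space and resolution width.
In \emph{Proc.\ FOCS}, 2019.

\bibitem[GLT80]{GLT80}
J.~R.~Gilbert, T.~Lengauer, and R.~E.~Tarjan.
The pebbling problem is complete in polynomial space.
\emph{SIAM Journal on Computing}, 9(3), 1980.

\bibitem[HP10]{HP10}
P.~Hertel and T.~Pitassi.
The PSPACE-completeness of black-white pebbling.
\emph{SIAM Journal on Computing}, 39(6), 2010. Conference version in
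\emph{Proc.\ FOCS}, 2007.

\bibitem[HU07]{HU07}
A.~Hertel and A.~Urquhart.
Game characterizations and the PSPACE-completeness of tree resolution space.
In \emph{Proc.\ CSL}, 2007.

\bibitem[Kra01]{Kra01}
J.~Kraj\'{\i}\v{c}ek.
On the weak pigeonhole principle.
\emph{Fundamenta Mathematicae}, 170, 2001.

\bibitem[Nor13]{Nor13}
J.~Nordstr\"om.
Pebble games, proof complexity, and time-space trade-offs.
\emph{Logical Methods in Computer Science}, 9(3), 2013.

\bibitem[NR09]{NR09}
J.~Nordstr\"om and A.~Razborov.
On minimal unsatisfiability and time-space trade-offs for $k$-DNF resolution.
arXiv preprint, October 2009. Conference version in \emph{Proc.\ ICALP}, 2011.

\bibitem[Pud03]{Pud03}
P.~Pudl\'ak.
On reducibility and symmetry of disjoint NP pairs.
\emph{Theoretical Computer Science}, 295, 2003.

\bibitem[Sav70]{Sav70}
W.~J.~Savitch.
Relationships between nondeterministic and deterministic tape complexities.
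\emph{Journal of Computer and System Sciences}, 4(2), 1970.

\end{thebibliography}

\end{document}
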